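\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Sharp Logarithmic Sobolev Inequalities for the Gibbs Measures of
One-Dimensional Focusing Non-Linear Schr\"odinger Equations}
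\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\itshape We prove a logarithmic Sobolev inequality for the generalized grand canonical ensemble of the focusing non-linear Schr\"odinger equation on a circle, for every power $2<p<6$ and the optimal range of the stabilizing exponent. At strong coupling the log-Sobolev constant and the spectral gap decay like the same power of the coupling constant, and we find both the power and the prefactor. For the ensemble with a sharp mass cutoff we prove the inequality whenever the measure exists, answering a question of Li, Li and Tolomeo. At $p=6$ and critical mass it holds for the noise covariance $(m^2-\Delta)^{-s}$, $0\le s\le1$, exactly when $s\le 1/2$, although there is a spectral gap for all these $s$.
\end{abstract}

\section{Introduction}

Let $\T$ be a circle of circumference $L$. We study the focusing non-linear Schr\"odinger equation (NLS) on $\T$ with Hamiltonian $H=H_0+V$, where
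\[
H_0(\phi)=\frac12\int_\T(|\phi'|^2+m^2|\phi|^2)\,\dd x,\qquad
V(\phi)=-\frac\lambda p\|\phi\|_p^p+\frac{\kappa}{2r}\|\phi\|_2^{2r},
\]
with $m,\lambda>0$ and $p>2$. Fields are complex, and the gradient $D$ refers to $\ip\phi\psi=\Re\int\overline\phi\psi$. Let $\mu_0$ be the Gaussian measure on $\Omega=C(\T;\mathbb C)$ with covariance $(m^2-\Delta)^{-1}$. The inverse temperature is set to $1$, which only rescales $\phi$, $\lambda$ and $\kappa$.

Two ensembles go back to Lebowitz, Rose and Speer \cite{LRS}. Both have the form
\[
\dd\mu=Z^{-1}e^{-V}\dd\varpi .
\]
In the \emph{generalized grand canonical ensemble}, $\kappa>0$ and $\varpi=\mu_0$; see \cite{CFL}. In the \emph{cutoff ensemble}, $\kappa=0$ and $\varpi$ is $\mu_0$ conditioned on $\|\phi\|_2^2\le K$. The cutoff ensemble exists for all $K$ if $p<6$ \cite{LRS,Bo}. For $p=6$ it exists exactly when $K$ is at most the mass $K_*$ of the soliton. This is due to Oh, Sosoe and Tolomeo \cite[Theorems 1.1 and 1.4]{OST}, who use the normalization $L=\lambda=1$.

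A heat bath is modelled by the equation
\[
\dd\phi=-iDH(\phi)\,\dd t-\tfrac12\sigma^2DH(\phi)\,\dd t+\sigma\,\dd\mathsf w,
\qquad \sigma^2=(m^2-\Delta)^{-s},\quad 0\le s\le1,
\]
where $\mathsf w$ is a cylindrical Brownian motion. The symmetric part of the generator corresponds to one half of the Dirichlet form
\[
\E_s(F)=\int_\Omega\ip{DF}{\sigma^2DF}\,\dd\mu .
\]
The log-Sobolev constant $\alpha_s$ and the spectral gap $\gamma_s$ are the largest numbers such that
\[
\Ent_\mu(F^2):=\int F^2\log\frac{F^2}{\mu(F^2)}\,\dd\mu\le\frac2{\alpha_s}\E_s(F),
\qquad \operatorname{Var}_\mu(F)\le\frac1{\gamma_s}\E_s(F)
\]
for all \emph{test functions}, meaning bounded real $C^1$ functions on $L^2(\T)$ with bounded gradient. One always has $\alpha_s\le\gamma_s$. These constants are the relaxation rates of the reversible dynamics, and they bound the rates from below when the Hamiltonian term is present.

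Lebowitz, Mounaix and Wang \cite{LMW} proved a spectral gap for a truncation to finitely many modes. Carlen, Fr\"ohlich and Lebowitz \cite{CFL} removed the truncation for $p\le4$. Carlen, Fr\"ohlich, Lebowitz and Wang \cite{CFLW} then proved $\alpha_s>0$ for $p=4$ and $r>5$, with a lower bound $\exp(-C\lambda^{w})$, $w>2$, for large $\lambda$. For the cutoff ensemble with $p\le4$, the inequality $\alpha_0>0$ is due to Blower, Brett and Doust \cite{BBD} and to Li, Li and Tolomeo \cite{LLT}. These log-Sobolev inequalities rest on a lower bound for the Hessian of $H$ on $L^2$-balls, which fails for $p>4$. It is shown in \cite{LLT} that the multiscale Bakry--\'Emery criterion with the heat-kernel decomposition also fails for $4<p<6$, and the inequality for $p>4$ is left open there.

We settle this question, including the endpoint $p=6$, $K=K_*$. We also replace the exponentially small bound of \cite{CFLW} by the exact asymptotics. For $p=4$, for example, the result holds for all $r>3$ and reads
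\[
\alpha_s\sim\gamma_s\sim c_*\,\lambda^{-2(r+s(r-1))/(r-3)}\qquad(\lambda\to\infty),
\]
with an explicit constant $c_*$.

\section{Logarithmic Sobolev inequalities and solitons}

We first collect the standard facts that we use, and then state the results. Put
\[
\Gamma_kf=\ip{Df}{(k^2-\Delta)^{-1}Df},\qquad \D_k(f)=\mu(\Gamma_kf).
\]
Comparing Fourier multipliers gives, for $k\ge m$,
\begin{equation}\label{comp}
k^{2-2s}\,\Gamma_kF\le\ip{DF}{\sigma^2DF},\qquad \D_k\le\E_1=\D_m\le m^{-2}k^2\D_k .
\end{equation}
The letters $f,h$ denote bounded Borel functions on $\Omega$ that are Lipschitz in the directions of $H^1$. Such functions and their $H^{-1}$ gradients are bounded limits in $\mu_0$-measure of smooth cylinder functions and their gradients \cite[Chapter 5]{Bog}. Inequalities involving $\Gamma_k$ therefore extend to them. For partitions of unity we use
\begin{equation}\label{IMS}
\Gamma_k(\chi f)\le2\chi^2\Gamma_kf+2f^2\Gamma_k\chi .
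\end{equation}

The following four facts can be found in \cite[Chapter 5]{BGL}. The first passes to $\Omega$ by Fourier truncation, since Fourier series converge uniformly $\mu_0$-almost surely.
\begin{itemize}
\item[(F1)] (Bakry--\'Emery.) Let $\tilde V$ be bounded and $C^2$ on an open convex set $\B$, and let the Hessian of $H_0+\tilde V$ be at least $c(k^2-\Delta)$ there. Then the probability measure proportional to $1_\B e^{-\tilde V}\mu_0$ satisfies $\Ent(f^2)\le\frac2c\int\Gamma_kf$.
\item[(F2)] (Holley--Stroock \cite{HS}.) $\Ent_\mu(f^2)=\inf_{t>0}\mu(\Lambda_t(f))$, where $\Lambda_t(f)=f^2\log(f^2/t)-f^2+t\ge0$. The infimum is attained at $t=\mu(f^2)$. Hence log-Sobolev inequalities survive bounded changes of the potential.
\item[(F3)] The entropy inequality $\mu(f^2h)\le\Ent_\mu(f^2)+\mu(f^2)\log\mu(e^h)$ holds, and $\Ent_\mu(\sum f_j^2)\le\sum\Ent_\mu(f_j^2)$. Also $\Ent_\mu(f^2)\le\Ent_\mu((f-\mu f)^2)+2\operatorname{Var}_\mu f$ (Rothaus). A log-Sobolev inequality with constant $\alpha$ gives $\log\mu(e^{th})\le t^2/2\alpha$ for centred $h$ with gradient of length at most $1$ (Herbst).
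\item[(F4)] The uniform measure on a circle of length $\ell$ has log-Sobolev constant $(2\pi/\ell)^2$, and log-Sobolev inequalities tensorize.
\end{itemize}
If $\mathcal Y=-\mathcal Y\subset\Omega$ is bounded and $\phi_0$ is smooth, the Cameron--Martin formula, the convexity of $\|\cdot\|_p^p$ and Jensen's inequality give
\begin{equation}\label{CM}
\int_{\phi_0+\mathcal Y}e^{\lambda\|\phi\|_p^p/p}\,\dd\mu_0\ge\mu_0(\mathcal Y)\,e^{-H_0(\phi_0)+\lambda\|\phi_0\|_p^p/p}.
\end{equation}

To work \emph{at scale $k$} means to write
\[
\phi(x)=A_ku(kx),\qquad A_k=(k^2/\lambda)^{1/(p-2)},\qquad E_k=kA_k^2,\qquad H(\phi)=E_k\HH(u).
\]
Then $u$ lives on the circle of length $kL$, its coupling constant is $1$, and
\begin{equation}\label{scal}
\Gamma_kf=E_k^{-1}\|D_uf\|_{H^{-1}}^2,\qquad
\ip{DF}{\sigma^2DF}=E_k^{-1}k^{2-2s}\|(m^2k^{-2}-\Delta)^{-s/2}D_uF\|_2^2 .
\end{equation}
The scale $k$ will always be large. The norm $\tn u=\|u\|_2+\|u\|_\infty$ is at most $C\|u\|_{H^1}$. So $\Gamma_k\chi\le C/E_k$ if $\chi$ is $1$-Lipschitz for $\tn u$, and $\Gamma_k\chi\le C/k$ if $\chi$ is $1$-Lipschitz for $\|\phi\|_\infty$. The operator $G=(1-\Delta)^{-1}$ is convolution with a probability density.

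Let $Q(y)=(p/2)^{1/(p-2)}\operatorname{sech}^{2/(p-2)}((p-2)y/2)$, $q=\|Q\|_2^2$, and $Q_a(y)=a^{1/(p-2)}Q(\sqrt a\,y)$. Let $W(z)$ be the real-linear derivative of $z\mapsto|z|^{p-2}z$. We need two classical facts about the equation
\begin{equation}\label{ode}
-U''+aU=|U|^{p-2}U\quad\text{on }\R,\qquad a\in\R .
\end{equation}
\begin{itemize}
\item[(S1)] If a solution $U\ne0$ vanishes at infinity, then $a>0$ and $U=e^{i\theta}Q_a(\cdot-\xi)$. Indeed, the first integrals $\Im(\overline UU')$ and $|U'|^2-a|U|^2+\frac2p|U|^p$ vanish, and this fixes the Cauchy data at a maximum of $|U|$ up to a phase.
\item[(S2)] The operator $\LL=-\Delta+1-W(Q)$ has exactly one negative eigenvalue, and its kernel is spanned by $Q'$ and $iQ$ \cite{W}. The function $\dot Q=\partial_aQ_a|_{a=1}$ satisfies $\LL\dot Q=-Q$ and $\ip{\dot Q}Q=(6-p)q/(4(p-2))$.
\end{itemize}

For $p<6$ put
\[
r_*=\frac{p+2}{6-p},\qquad d=(6-p)(r-r_*).
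\]
If $r>r_*$, define $N$ by
\begin{equation}\label{N}
N^2=\kappa\,(qA_N^2/N)^{r-1},\qquad\text{that is,}\qquad N^d=\lambda^{2(r-1)}(\kappa q^{r-1})^{2-p}.
\end{equation}
Then $A_NQ(Nx)$ is a critical point of $H$ on the line when $m=0$. Our main result is the following.

\begin{thm}\label{main}
Consider the grand canonical ensemble with $2<p<6$, $r>r_*$ and $0\le s\le1$. For all $\lambda,\kappa>0$ we have $Z<\infty$ and $\alpha_s>0$. As $\lambda\to\infty$ with the other parameters fixed,
\[
\alpha_s\sim\gamma_s\sim\frac1\tau,\qquad
\tau:=\Big(\frac L{2\pi}\Big)^2E_N\,N^{2s}\,\big\|(-\Delta)^{s/2}Q'\big\|_{L^2(\R)}^2 .
\]
By \eqref{N}, $\tau$ is a constant multiple of $\lambda^{4(r+s(r-1))/d}$.
\end{thm}

\begin{thm}\label{cut}
Consider the cutoff ensemble with $0\le s\le1$ and $Z<\infty$. For $p=6$ put $K_*=\lambda^{-1/2}q$.
\begin{itemize}
\item[(i)] If $2<p<6$, or if $p=6$ and $K<K_*$, then $\alpha_s>0$.
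\item[(ii)] If $p=6$ and $K=K_*$, then $\gamma_s>0$, while $\alpha_s>0$ if and only if $s\le1/2$.
\end{itemize}
\end{thm}

\begin{remark}
The range $r>r_*$ is the largest one in which the measure exists for all $\lambda$. To see this, use \eqref{CM} with $\mathcal Y$ the unit ball of $\Omega$ and $\phi_0=k^{2/(p-2)}\zeta(kx)$, where $\zeta$ is a fixed bump. Each of $H_0(\phi_0)$, $\|\phi_0\|_p^p$ and $\|\phi_0\|_2^{2r_*}$ is of order $k^{(p+2)/(p-2)}$. So $Z=\infty$ if $r\le r_*$ and $\lambda$ is large. We do not treat $r=r_*$ with small $\lambda$, or the large-$\lambda$ asymptotics of the cutoff ensemble. Our upper bounds concern $\E_s$ only, and the Hamiltonian term may speed up relaxation.
\end{remark}

The number $\tau$ is the time scale on which the centre of the soliton diffuses around $\T$, and the main work is to show that no other motion is as slow. Concentration near solitons in related limits is studied in \cite{TW,SS}. Combining a local inequality with an escape estimate is a familiar scheme in finite dimensions \cite{MS,GHS}. Here the dimension is infinite, the rescaled circle grows with $\lambda$, and there are many length scales, so these results do not apply directly.

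Below, $c$ and $C$ may depend on the fixed parameters. They never depend on $k$, and in Sections \ref{s3}--\ref{s5} they do not depend on $\lambda$ unless this is stated.

\section{Transport comparison}\label{s3}

In this section we prove a log-Sobolev inequality with a defect, using only the first derivative of $V$. The above-tangent inequality has been used for this purpose in \cite{BK,CGW}. Write $S(\cdot|\cdot)$ for relative entropy.

\begin{lm}\label{def}
In the setting of either theorem, let $f$ have bounded support and let $\nu=f^2\mu$ be a probability measure. Then
\begin{equation}\label{tr}
S(\nu|\varpi)\le4\E_1(f)+2\lambda\,\nu(\|\phi\|_p^p)+C(1+\lambda).
\end{equation}
If $p<6$, then $Z<\infty$ and, for all $f$,
\begin{equation}\label{dlsi}
\Ent_\mu(f^2)\le8\E_1(f)+CB\,\mu(f^2),
\end{equation}
where $B=1+\lambda^{4r/d}$ in the grand canonical ensemble and $B=1+\lambda^{4/(6-p)}$ in the cutoff ensemble.
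\end{lm}

\begin{proof}
First replace $\Omega$ by the trigonometric polynomials of degree at most $n$. There $Z<\infty$, because $2r_*>p$. We may take $f$ positive and $C^1$. The measure $\varpi$ is a Gaussian restricted to a convex set. The above-tangent inequality (\cite{OV,CE}; for convex domains see \cite[Section 10.1.1 and Theorem 10.4.9]{AGS}) gives a coupling $\phi\sim\nu$, $\psi\sim\varpi$ such that $v=\phi-\psi$ satisfies
\[
S(\nu|\varpi)+\mathbb EH_0(v)\le\mathbb E\Big\langle D\log\frac{\dd\nu}{\dd\varpi}(\phi),v\Big\rangle=\mathbb E\ip{(2Df/f-DV)(\phi)}{v}.
\]
The term with $Df$ is at most $4\E_1(f)+\frac12\mathbb EH_0(v)$. Since $V_2=\frac\kappa{2r}\|\cdot\|_2^{2r}$ is convex,
\[
-\ip{DV(\phi)}v\le2\lambda\|\phi\|_p^p+\lambda\|\psi\|_p^p-V_2(\phi)+V_2(\psi).
\]
The moments of $\psi$ are bounded uniformly in $n$. Hence
\begin{equation}\label{tr2}
S(\nu|\varpi)+\tfrac12\mathbb EH_0(v)+\nu(V_2)\le4\E_1(f)+2\lambda\,\nu(\|\phi\|_p^p)+C(1+\lambda).
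\end{equation}
If $f$ is a cylinder function times a smooth cutoff in $\|\phi\|_p$, we can let $n\to\infty$ by bounded convergence. This gives \eqref{tr} for such $f$, and then in general by approximation.

Let $p<6$. The inequality $\|v\|_p^p\le CH_0(v)^{(p-2)/4}\|v\|_2^{(p+2)/2}$ gives
\[
\lambda\|v\|_p^p\le\epsilon H_0(v)+C_\epsilon\lambda^{4/(6-p)}\|v\|_2^{2r_*}\le\epsilon H_0(v)+\epsilon V_2(v)+C'_\epsilon B .
\]
The last step uses Young's inequality and $r>r_*$ in the grand canonical case, and $\|v\|_2^2\le4K$ in the cutoff case. Inserting $\phi=v+\psi$ in \eqref{tr2} and taking $\epsilon$ small, we obtain
\[
S(\nu|\varpi)+\tfrac12\nu(V_2)+\lambda\,\nu(\|\phi\|_p^p)\le4\E_1(f)+CB .
\]
Now $S(\nu|\mu)=S(\nu|\varpi)+\nu(V)+\log Z$. The choice $f=1$ gives $\log Z\le CB$, and then \eqref{dlsi} follows, uniformly in $n$. The bound on $Z$ for $(2\lambda,2\kappa)$ shows that the truncated densities are bounded in $L^2(\mu_0)$, so we may let $n\to\infty$.
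\end{proof}

The defect is removed by a standard argument; compare \cite{A}.

\begin{lm}\label{tight}
If $\Ent_\mu(F^2)\le B'(\E_s(F)+\mu(F^2))$ for some $B'$ and all test functions, then $\alpha_s>0$.
\end{lm}

\begin{proof}
Let $\B=\{\|\phi\|_\infty<R\}$ and $h=F-\mu(F\,|\,\B)$. By (F1) and (F2),
\begin{equation}\label{locP}
\mu(1_\B h^2)\le C_{R,\lambda}\,\E_1(F).
\end{equation}
Apply the entropy inequality to $2(B'+1)1_{\B^c}$, with $R$ so large that the exponential of this function has mean at most $e$. This gives $\mu(1_{\B^c}h^2)\le\frac12\E_s(F)+\frac12\mu(h^2)$. So $\gamma_s>0$, and Rothaus' inequality gives $\alpha_s>0$.
\end{proof}

This proves $\alpha_s>0$ for $p<6$ in both theorems.

\section{Instability away from the solitons}\label{s4}

In Sections \ref{s4} and \ref{s5} we are in the setting of Theorem \ref{main}, with $\lambda$ large. Put $E=E_N$. By \eqref{N} and \eqref{comp},
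\begin{equation}\label{sizes}
\lambda\le N^2\le E\asymp\lambda^{4r/d},\qquad EN^2\,\Gamma_NF\le C\tau\ip{DF}{\sigma^2DF}.
\end{equation}
At scale $N$, let $g=(\xi,\theta)$ range over the torus $(\R/NL\Z)\times(\R/2\pi\Z)$. For a Schwartz function $\zeta$, let $\zeta_g$ be the periodization of $e^{i\theta}\zeta(\cdot-\xi)$. Define
\[
\U_\delta=\{u:\ \tn{u-Q_g}<\delta\text{ for some }g\}.
\]

\begin{prop}\label{esc}
For all $\delta>0$ and $j\in\mathbb N$ there is $C$ such that, for large $\lambda$ and all $h$,
\[
\mu(1_{\U_\delta^c}h^2)\le C\lambda^{-2/p}N^2\D_N(h)+C\lambda^{-j}\mu(h^2).
\]
In particular, $\mu(\U_\delta^c)\le C\lambda^{-j}$.
\end{prop}

We shall see that a field outside $\U_\delta$ has small mass, or a large energy gradient, or an unstable direction. One lemma deals with each case. Put $\omega(\phi)=m^2+\kappa\|\phi\|_2^{2r-2}$ and $b=1/(pr)$.

\begin{lm}\label{small}
If $f$ is supported in $\{\|\phi\|_2\le2\lambda^b\}$, then $\mu(f^2)\le C\lambda^{-2/p}N^2\D_N(f)$.
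\end{lm}

\begin{proof}
Condition $\mu$ on a line $\{\phi+t:t\in\R\}$, and write the conditional density as $e^{-v(t)}$. Then
\[
v''(t)\le(2r-1)L\,\omega(\phi+t)-\lambda\int_\T|\Re\phi(x)+t|^{p-2}\dd x .
\]
With $z=fe^{-v/2}$ we have $\int(\partial_tf)^2e^{-v}=\int[(z')^2+(\frac14(v')^2-\frac12v'')z^2]$. By scaling, $-\partial_t^2+\frac12L\lambda|t-t_0|^{p-2}\ge c\lambda^{2/p}$ for every $t_0$. Take $t_0=-\Re\phi(x)$ and average over $x$. This gives
\[
\mu((\partial_tf)^2)\ge\mu((c\lambda^{2/p}-C\omega)f^2).
\]
Finally, $\omega=o(\lambda^{2/p})$ on the support of $f$, and $(\partial_tf)^2\le LN^2\Gamma_Nf$.
\end{proof}

\subsection{The size of the gradient}

The Hessian of $H$ has a good \emph{upper} bound, and this forces $DH$ to be no larger than a Gaussian field. We state this for general vector fields and for either ensemble, for use in Section \ref{s6}. In the present section $X_\eta$ is simply the constant field $\eta$.

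\begin{lm}\label{stein}
Work at a scale $k$ with $E_k\ge1$. Let $f$ have bounded support and let $\nu=f^2\mu$ be a probability measure. Let $X_\eta$ be smooth vector fields, linear in the smooth function $\eta$. Suppose that on the support of $\nu$
\[
\|X_\eta\|_{H^1}+|\dv X_\eta|\le C_0\|\eta\|_{H^1},\qquad X_\eta X_\eta\HH\le C_0\|\eta\|_{H^1}^2,
\]
and that for $h$ vanishing wherever $f$ does,
\begin{equation}\label{ibp}
\mu(X_\eta h)=\mu\big(h\,(E_kX_\eta\HH-\dv X_\eta)\big).
\end{equation}
Define $w=w(u)$ by $X_\eta\HH=\ip w{(1-\Delta)\eta}$. Then
\[
\nu(\|w\|_\infty)\le CE_k^{-1/2}\big(\sqrt{\log k}+\D_k(f)^{1/2}\big),\qquad
\nu(\|w\|_2)\le CE_k^{-1/2}\big(\sqrt k+\D_k(f)^{1/2}\big).
\]
\end{lm}

\begin{proof}
Take smooth $\zeta_1,\dots,\zeta_n$ in the unit ball of $L^1$ for the first bound, or of $L^2$ for the second. In both cases $\|G\zeta_i\|_{H^1}\le C$. Put $X_i=X_{G\zeta_i}$ and $z_i=E_kX_i\HH=E_k\ip w{\zeta_i}$. The symmetric part of the matrix $(X_iz_j)$ is at most $M=(C_0E_k\ip{\zeta_i}{G\zeta_j})$. Let $Y$ be a centred Gaussian vector with covariance $M$, and let $\Phi(z)=\epsilon\log\sum_i2\cosh(z_i/\epsilon)$. As in Stein's method \cite{Ba}, the function
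\[
\Psi(z)=\int_0^\infty\mathbb E\big[\Phi(e^{-t}z+\sqrt{1-e^{-2t}}\,Y)-\Phi(Y)\big]\dd t
\]
solves $z\cdot\nabla\Psi-\operatorname{Tr}(M\nabla^2\Psi)=\Phi-\mathbb E\Phi(Y)$. Like $\Phi$, it is convex and satisfies $\sum_i|\partial_i\Psi|\le1$. Convexity gives $\sum_iX_i[\partial_i\Psi(z)]\le\operatorname{Tr}(M\nabla^2\Psi)$. Apply \eqref{ibp} to $X_i$ and $h=f^2\partial_i\Psi(z)$, and sum over $i$:
\[
\nu(\Phi(z))\le\mathbb E\Phi(Y)+C\mu(|f|\,\|D_uf\|_{H^{-1}})+C\le\mathbb E\Phi(Y)+C(E_k\D_k(f))^{1/2}+C .
\]
Let $\epsilon\to0$, so that $\Phi(z)\to\max_i|z_i|$, and let the $\zeta_i$ exhaust a dense subset of the unit ball. The Gaussian field with covariance $G$ on the circle of length $kL$ has expected supremum norm $O(\sqrt{\log k})$ and expected $L^2$ norm $O(\sqrt k)$. Both bounds follow.
\end{proof}

\subsection{Unstable directions}

Let
\[
S_k=\{\phi:\ \|\phi\|_2\ge\lambda^b,\ \ k^2/16\le\omega(\phi)+\lambda\|\phi\|_\infty^{p-2}\le k^2\}.
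\]
If $S_k\neq\emptyset$, then $k^2\ge\lambda$ and $A_k\ge c\lambda^b$. Work at scale $k$ and put $a=\omega/k^2$. On $S_k$ we have $\frac1{16}\le a+\|u\|_\infty^{p-2}\le1$. The function $w=G\,D\HH$ and the Hessian are
\begin{gather}
w=u-G[(1-a+|u|^{p-2})u],\label{w}\\
\HH''_u(\eta)=\|\eta'\|_2^2+a\|\eta\|_2^2-\ip\eta{W(u)\eta}+(2r-2)\Big(a-\frac{m^2}{k^2}\Big)\frac{\ip u\eta^2}{\|u\|_2^2}.\label{hess}
\end{gather}
In particular, $|\HH_u''(\eta)|\le C\|\eta\|_{H^1}^2$ on $S_k$. Fix $\delta>0$, and let $\Sigma_k$ be the subset of $S_k\setminus\U_\delta$ on which $\|w\|_\infty\le1/A_k$.

\begin{lm}\label{unst}
For large $\lambda$ and every $k$ there are smooth unit vectors $\eta_1,\dots,\eta_n$ of $H^1$, with $n\le Ck^2$, such that $\min_j\HH''_u(\eta_j)\le-c$ for every $u\in\Sigma_k$. Here $c,C>0$ depend on $\delta$.
\end{lm}

\begin{proof}
Fix a sequence $\zeta_i\in C_c^\infty(\R)$ that is dense in the unit sphere of $H^1(\R)$. Let $\mathcal F_J$ consist of the functions $\cos t\,\zeta_i(\cdot-y_1)+\sin t\,\zeta_j(\cdot-y_2)$ with $i,j\le J$ whose two summands fit disjointly on the circle. For fixed $J$ and $\epsilon$, this set has an $\epsilon$-net with $O(k^2)$ elements. So it suffices to find $J$ such that $\inf_{\mathcal F_J}\HH_u''\le-1/J$ whenever $\lambda\ge J$ and $u\in\Sigma_k$.

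Suppose that there is a counterexample $u_J$ for every $J$. We pass to subsequences freely. Since $\|\phi_J\|_2\to\infty$ and $\|w_J\|_\infty\le1/A_k$,
\begin{equation}\label{wsm}
\|w_J\|_\infty=o(\|u_J\|_\infty),\qquad\|w_J\|_2=o(\|u_J\|_2).
\end{equation}
Taking supremum norms in \eqref{w} gives $a_J\le\|u_J\|_\infty^{p-2}+o(1)$, so $\|u_J\|_\infty\ge c$. Translate a maximum of $|u_J|$ to $0$. The functions $u_J-w_J$ are bounded in $C^2$. Hence $a_J\to a\in[0,1]$, and $u_J$ converges locally uniformly to a bounded solution $U\ne0$ of \eqref{ode}.

\emph{Case 1: $|u_J(y_J)|\ge c$ at points whose distance from $0$ tends to infinity.} Around $y_J$ we obtain a second nonzero bounded solution. For any such solution $U$ and any real cutoff $\chi$, testing \eqref{ode} with $\chi^2U$ gives
\[
\ip{\chi U}{(-\Delta+a-W(U))\chi U}=\int(\chi')^2|U|^2-(p-2)\int\chi^2|U|^p .
\]
This is negative when $\chi$ is wide enough. So each of the two limiting quadratic forms is negative on some $\zeta_i$. Place these two functions at $0$ and $y_J$, and choose $t$ so that their combination is orthogonal to $u_J$. The last term of \eqref{hess} then vanishes. Thus $\inf_{\mathcal F_J}\HH''_{u_J}\le-c$ for large $J$, a contradiction.

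\emph{Case 2: no subsequence has such points.} Then $U$ vanishes at infinity, so $a>0$ and $U=e^{i\theta}Q_a$ by (S1). Let $U_J$ be its periodization. Then $v=u_J-U_J$ tends to $0$ uniformly. Since $|U_J|^{p-2}$ is bounded in $L^2$,
\[
\big\||u_J|^{p-2}u_J-|U_J|^{p-2}U_J\big\|_2\le C\big\|(|U_J|^{p-2}+|v|^{p-2})v\big\|_2\le o(1)(1+\|v\|_2).
\]
Subtract the equation for $U_J$ from \eqref{w} and use \eqref{wsm}. We find $\|v\|_2\le(1-a+o(1))\|v\|_2+o(1)$, so $\tn v\to0$. With $k_1=k\sqrt a$, it follows that $\|\phi_J\|_2^2\sim qA_{k_1}^2/k_1$. Also $k_1^2\sim\omega(\phi_J)\sim\kappa\|\phi_J\|_2^{2r-2}$. Since $d\ne0$, comparison with \eqref{N} gives $k_1/N\to1$. Hence $\phi_J\in\U_\delta$ for large $J$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{esc}]
We first show that
\begin{equation}\label{onek}
\mu(f^2)\le C\D_k(f)\quad\text{if $f$ vanishes outside }S_k\setminus\U_\delta .
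\end{equation}
Let $\nu=f^2\mu$ be a probability measure. Lemma \ref{stein} and Markov's inequality give
\[
\nu(\Sigma_k^c)\le Ck^{-1/2}\big(\sqrt{\log k}+\D_k(f)^{1/2}\big).
\]
Let $\Sigma_{k,j}$ be the part of $\Sigma_k$ where $\HH''(\eta_j)\le-c$. Measuring distance by $\|\phi\|_\infty$, put
\[
\vartheta_j=(1-\operatorname{dist}(\phi,\Sigma_{k,j}))_+,\qquad\chi_j=\vartheta_j^4\Big(1+\sum\nolimits_i\vartheta_i^8\Big)^{-1/2}.
\]
Then $\frac121_{\Sigma_k}\le\sum_j\chi_j^2\le1$. By H\"older's inequality,
\[
\sum_j\Gamma_k\chi_j\le\frac Ck\,\frac{\sum_j\vartheta_j^6}{1+\sum_j\vartheta_j^8}\le\frac{Cn^{1/4}}k\le Ck^{-1/2}.
\]
Changing $\phi\in S_k$ by at most $1$ in supremum norm changes the form \eqref{hess} by $o(1)$, because $A_k$ and $\|\phi\|_2$ tend to infinity. So $\HH''(\eta_j)\le-c/2$ where $\chi_j\neq0$. For a unit vector $\eta$, expanding $\mu((\partial_\eta h-hE_k\partial_\eta\HH)^2)\ge0$ and integrating by parts gives
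\[
-\mu(\HH''(\eta)h^2)\le E_k^{-1}\mu((\partial_\eta h)^2)\le\D_k(h).
\]
Take $\eta=\eta_j$ and $h=\chi_jf$, and sum using \eqref{IMS}. We get $\nu(\Sigma_k)\le C\D_k(f)+Ck^{-1/2}$. Together with the bound on $\nu(\Sigma_k^c)$, this proves \eqref{onek}.

Next let $f$ vanish on $\U_\delta$ and on $\{\|\phi\|_2<\lambda^b\}$. On $\{\|\phi\|_2\ge1\}$, the function $\log(\omega+\lambda\|\phi\|_\infty^{p-2})$ is locally $C$-Lipschitz for $\|\phi\|_\infty$. Use it to form a partition $\sum\chi_k^2=1$ over dyadic $k$, subordinate to the sets $S_k$, with $\Gamma_k\chi_k\le C/k$. Apply \eqref{onek} to each $\chi_kf$ and sum. Since $k^2\ge\lambda$, the errors in \eqref{IMS} can be absorbed, and $\Gamma_k\le\max(1,N^2/k^2)\Gamma_N\le\lambda^{-1}N^2\Gamma_N$. Thus $\mu(f^2)\le C\lambda^{-1}N^2\D_N(f)$.

Combine this with Lemma \ref{small} through a partition in $\|\phi\|_2/\lambda^b$, whose members satisfy $N^2\Gamma_N\chi\le C$. We obtain $\mu(f^2)\le C\lambda^{-2/p}N^2\D_N(f)$ for every $f$ that vanishes on $\U_\delta$.

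Apply this with $\delta/2$ in place of $\delta$ to $f=\chi h$, where $\chi=0$ on $\U_{\delta/2}$, $\chi=1$ outside $\U_\delta$, and $\Gamma_N\chi\le C/E$. Since $N^2\le E$,
\[
\mu(1_{\U_\delta^c}h^2)\le C\lambda^{-2/p}\big(N^2\D_N(h)+\mu(1_{\U_{\delta/2}^c}h^2)\big).
\]
Finitely many iterations complete the proof.
\end{proof}

\section{Diffusion along the solitons}\label{s5}

We work at scale $N$. In this section $\epsilon$ denotes any quantity that tends to zero, uniformly in the fields and test functions, when first $\lambda\to\infty$ and then $\delta\to0$.

\begin{prop}\label{loc}
For small $\delta$, large $\lambda$ and every test function $F>0$, there is $t>0$ such that
\[
\mu(1_{\U_{\delta^2}}F^2)\le2t,\qquad\mu(1_{\U_{\delta^2}}\Lambda_t(F))\le2(1+\epsilon)\,\tau\,\E_s(F).
\]
\end{prop}

\begin{proof}
As in \cite{CFLW}, we restore convexity by a perturbation of finite rank. Here the rank is two, and the perturbation disappears on averaging over $g$. Let $T_1=\partial_\xi Q_g$, $T_2=\partial_\theta Q_g$ and $\B=\{\tn\psi<\delta\}$. Put
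\[
\Pi_g\psi=(\ip\psi{T_1},\ip\psi{T_2}),\qquad\mathcal K_g(\psi)=\HH(Q_g+\psi)+\tfrac12|\Pi_g\psi|^2 .
\]
Let $\mu_g$ be the law of $\psi=u-Q_g$ under the probability measure proportional to $1_\B(\psi)e^{-E|\Pi_g\psi|^2/2}\mu$. Its formal density is $1_\B e^{-E\mathcal K_g}$. By the Cameron--Martin formula, its density relative to the Gaussian measure is $C^1$ in $g$. By symmetry, its normalization does not depend on $g$.

\emph{Step 1: convexity.} On the line, consider the form $\ip\eta{\LL\eta}+c_r\ip Q\eta^2$ with $c_r=2(r-1)/q$. Write $\eta=x\dot Q+\eta_0$ with $\eta_0\perp Q$. By (S2), the form equals
\[
x^2\ip{\dot Q}Q\big(c_r\ip{\dot Q}Q-1\big)+\ip{\eta_0}{\LL\eta_0}.
\]
The inequality $c_r\ip{\dot Q}Q>1$ is exactly the condition $r>r_*$. The space $Q^\perp$ is $\LL$-orthogonal to the negative direction $\dot Q$. So the last term is nonnegative, and it vanishes only on the kernel of $\LL$. Adding $\ip\eta{Q'}^2+\ip\eta{iQ}^2$ therefore gives a strictly positive form.

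This form is $\|\eta\|_{H^1}^2$ plus terms with exponentially localized coefficients. Hence its periodic version is at least $c\|\eta\|_{H^1}^2$ on all long circles: otherwise a weak limit of unit vectors would be a nonzero function on which the form is nonpositive. By \eqref{hess}, the Hessian of $\mathcal K_g$ on $\B$ differs from the periodic version by at most $\epsilon\|\eta\|_2^2$. So (F1) gives
\begin{equation}\label{fib}
\Ent_{\mu_g}(f^2)\le C\mu_g(\Gamma_Nf),
\end{equation}
with $C$ independent of $\delta$.

\emph{Step 2: averaging.} We use a two-scale argument in the manner of \cite{GOVW}. Let $\tilde\mu$ be the law of $Q_g+\psi$, where $g$ is uniform and $\psi\sim\mu_g$. Evaluate $F$ at $Q_g+\psi$, and put $\bar F(g)^2=\mu_g(F^2)$. Then
\[
\partial_j\bar F^2=2\mu_g(F\,\partial_{T_j}F)-E\mu_g(F^2R_j),\qquad
R_j=\ip{D\HH(Q_g+\psi)}{T_j}+\sum_i\ip\psi{T_i}\ip\psi{\partial_jT_i}.
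\]
Taking $F=1$ shows that $\mu_g(R_j)=0$. The functions $Q'$ and $iQ$ lie in the kernel of $\LL$ and are orthogonal to $Q$. Therefore $\|D_\psi R_j\|_{H^{-1}}\le\epsilon$ on $\B$. By \eqref{fib} and Herbst's bound, $\log\mu_g(e^{xER_j})\le\epsilon x^2E$ for real $x$. Use the entropy inequality, optimize over $x$, and apply \eqref{fib} again. The result is
\[
|\partial_j\bar F|\le\mu_g((\partial_{T_j}F)^2)^{1/2}+\epsilon\,\mu_g(E\,\Gamma_NF)^{1/2}.
\]
By \eqref{scal}, $(\partial_{T_2}F)^2\le CE\,\Gamma_NF$. Also $\|(m^2N^{-2}-\Delta)^{s/2}T_1\|_2\to\|(-\Delta)^{s/2}Q'\|_2$, so
\[
(NL/2\pi)^2(\partial_{T_1}F)^2\le(1+\epsilon)\,\tau\ip{DF}{\sigma^2DF}.
\]
Now $\Ent_{\tilde\mu}(F^2)$ is the average of $\Ent_{\mu_g}(F^2)$ plus the entropy of $\bar F^2$ on the torus. By \eqref{fib}, (F4) and \eqref{sizes},
\begin{equation}\label{mix}
\Ent_{\tilde\mu}(F^2)\le2(1+\epsilon)\,\tau\int\ip{DF}{\sigma^2DF}\,\dd\tilde\mu .
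\end{equation}

\emph{Step 3: comparison with $\mu$.} We have $\tilde\mu=\rho\mu/\mu(\rho)$, where
\[
\rho(u)=\frac{Eq\|Q'\|_2^2}{2\pi}\iint1_\B(u-Q_g)\,e^{-E|\Theta(g)|^2/2}\,\dd\xi\,\dd\theta,\qquad\Theta(g)=\Pi_g(u-Q_g).
\]
If $u-Q_{g_0}\in\B$, the integrand vanishes outside a disc $|g-g_0|\le C\delta$. On this disc the derivative of $\Theta$ is within $\epsilon$ of $-\operatorname{diag}(\|Q'\|_2^2,q)$. So $\Theta$ is injective there, and a change of variables gives $\rho\le1+\epsilon$ everywhere.

If $\tn{u-Q_{g_0}}<\delta^2$, the indicator equals $1$ on a disc $|g-g_0|\le c\delta$. Since $|\Theta(g_0)|\le C\delta^2$, the image of that disc contains a disc of radius $c'\delta$ about $0$. As $E\to\infty$, we get $\rho\ge1-\epsilon$ on $\U_{\delta^2}$. The proposition follows from \eqref{mix} and (F2), with $t=\tilde\mu(F^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Lower bound for $\alpha_s$.} Fix a small $\delta$. We may assume $F>0$. Take $t$ from Proposition \ref{loc} and put $h=F-\sqrt t$. Elementary calculus gives
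\[
h^2\le\Lambda_t(F)\le Ch^2\big(1+\log_+(h^2/t)\big).
\]
Propositions \ref{loc} and \ref{esc}, with \eqref{sizes}, show that $\mu(h^2)\le C\tau\E_s(F)$. Let $f=\chi h$, where $\chi=0$ on $\U_{\delta^2/2}$, $\chi=1$ outside $\U_{\delta^2}$, and $\Gamma_N\chi\le C/E$. Apply Proposition \ref{esc} again, with $j>4r/d$. Together with \eqref{comp} and \eqref{sizes}, it gives
\begin{equation}\label{out}
\E_1(F)+\E_1(f)+E\mu(f^2)\le o(\tau)\,\E_s(F).
\end{equation}

If $\mu(f^2)>t$, then $\mu(F^2)\le4t+2\mu(f^2)\le6\mu(f^2)$. In this case \eqref{dlsi} and \eqref{out} give $\Ent_\mu(F^2)\le o(\tau)\E_s(F)$. If $\mu(f^2)\le t$, the same two inequalities give
\[
\mu(1_{\U_{\delta^2}^c}\Lambda_t(F))\le C\big(\Ent_\mu(f^2)+\mu(f^2)\big)\le o(\tau)\,\E_s(F).
\]
Then (F2) and Proposition \ref{loc} give $\Ent_\mu(F^2)\le2(1+\epsilon)\tau\E_s(F)$. Hence $\liminf\tau\alpha_s\ge1$.

\emph{Upper bound for $\gamma_s$.} Let $\zeta$ be real and odd, with Fourier transform in $C_c^\infty(\R\setminus\{0\})$ and $\ip{Q'}\zeta=1$. Let $u$ be within $L^2$-distance $\delta$ of some $Q_{g_0}$, and consider the equations
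\[
\ip u{\zeta_g}=\ip u{i\zeta'_g}=0 .
\]
They hold for $u=Q_g$, and near $g_0$ their derivative in $g$ is within $\epsilon$ of the identity. So they have a unique solution $g(u)=(\xi(u),\theta(u))$ near $g_0$. It is smooth and equivariant under translations, and
\[
D_u\xi=-(1+\epsilon)\zeta_g+\epsilon\,i\zeta'_g .
\]
Let $F=\chi(\|u-Q_{g(u)}\|_2)\cos(2\pi\xi(u)/NL)$, extended by zero. Here $\chi$ is smooth, equals $1$ near $0$, and vanishes beyond $\delta/2$. By Proposition \ref{esc}, the cutoff equals $1$ outside a set whose measure is $O(\lambda^{-j})$ for every $j$. Translation invariance and \eqref{scal} give $\mu(F)=0$, $\mu(F^2)\to\frac12$, and
\[
\E_s(F)\le(\tfrac12+\epsilon)(2\pi/L)^2E^{-1}N^{-2s}\|(-\Delta)^{-s/2}\zeta\|_2^2 .
\]
The infimum over $\zeta$ of the last factor is $\|(-\Delta)^{s/2}Q'\|_2^{-2}$. Hence $\limsup\tau\gamma_s\le1$. Since $\alpha_s\le\gamma_s$, the theorem follows.
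\end{proof}

\section{The critical power}\label{s6}

We turn to the cutoff ensemble with $p=6$, $K\le K_*$ and $\lambda$ fixed. At scale $k$ we have $E_k=\lambda^{-1/2}k^2$, and the cutoff reads $\|u\|_2^2\le\lambda^{1/2}K\le q$. Every $Q_a$ has mass $q$ and satisfies $\frac12\|Q_a'\|_2^2=\frac16\|Q_a\|_6^6$. Let $\M$ be the set of periodizations of $e^{i\theta}Q_a(\cdot-\xi)$ with $\frac18\le Q_a(0)\le2$. In this section we put
\[
S_k=\{\tfrac14\le\|u\|_\infty\le1\},\qquad\V_\delta=\{u:\tn{u-U}<\delta\text{ for some }U\in\M\}.
\]
All statements are for large $k$.

To avoid boundary terms we use vector fields tangent to the spheres of constant mass. Let $\zeta$ be smooth with $\|\zeta\|_{H^2}\le C$. On $S_k\cap\{|\ip u\zeta|\ge c\}$ put
\begin{equation}\label{X}
X_\eta=\eta-\frac{\ip u\eta}{\ip u\zeta}\,\zeta,\qquad\dv X_\eta=-\partial_\zeta\frac{\ip u\eta}{\ip u\zeta}.
\end{equation}
Since $X_\eta$ annihilates all functions of $\|u\|_2$, Gaussian integration by parts gives \eqref{ibp}. Moreover,
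\[
X_\eta\HH=\ip{-u''+a(u)u-|u|^4u}\eta,\qquad a(u)=\frac{\ip u{\zeta''}+\ip{|u|^4u}\zeta}{\ip u\zeta}.
\]
The function $a(u)$ and its $L^2$ gradient are bounded. So Lemma \ref{stein} applies, and $w$ is given by \eqref{w} with $a=a(u)$.

\begin{lm}\label{far}
Let $\delta>0$. If $f$ vanishes outside $S_k\setminus\V_\delta$, then $\Ent_\mu(f^2)+k^2\mu(f^2)\le C_\delta\E_1(f)$.
\end{lm}

\begin{proof}
Let $\nu=f^2\mu$ be a probability measure. On its support $\|\phi\|_6^6\le Ck^2$. By \eqref{tr},
\[
\Ent_\mu(f^2)-\log Z\le S(\nu|\varpi)\le4\E_1(f)+Ck^2 .
\]
It remains to rule out $\E_1(f)=o(k^2)$ along a sequence $k\to\infty$. Suppose that this occurs.

Let $\varrho$ be a smooth mollifier supported in $[-\epsilon_0,\epsilon_0]$. Under $\mu_0$, the Gaussian field $u-\varrho*u$ has pointwise variance at most $C\epsilon_0k^{-2}$ and expected supremum $o(1)$. Gaussian concentration gives
\[
\varpi(\|u-\varrho*u\|_\infty>\tfrac18)\le Ce^{-ck^2/\epsilon_0}.
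\]
Fix $\epsilon_0$ small. Since $S(\nu|\varpi)\le Ck^2$, the entropy inequality gives $\nu(\|\varrho*u\|_\infty\ge\frac18)\ge\frac12$.

On this event $|\ip u{\zeta_j}|\ge\frac1{16}$ for some $j$, where the $\zeta_j$ are the translates of $\varrho(-\,\cdot)$ and $i\varrho(-\,\cdot)$ along a grid of small fixed mesh. Let $\chi_j$ be a Lipschitz function of $|\ip u{\zeta_j}|$ that equals $0$ below $\frac1{32}$ and $1$ above $\frac1{16}$. Since $\sum_j\ip u{\zeta_j}^2\le C$, only boundedly many $\chi_j$ are nonzero at any $u$. So $\sum_j\D_k(\chi_jf)=o(k^2)$, while $\sum_j\mu(\chi_j^2f^2)\ge\frac12$. For some $j$, therefore, $\D_k(\chi_jf)/\mu(\chi_j^2f^2)=o(k^2)$. Lemma \ref{stein} with $\zeta=\zeta_j$ now yields fields $u_k\in S_k\setminus\V_\delta$ with $\|u_k\|_2^2\le q$ and $\|w_k\|_\infty\to0$.

Centre $u_k$ at a maximum of its modulus. As before, a subsequence converges locally uniformly to a solution $U\ne0$ of \eqref{ode}. It is Lipschitz and square integrable, so by (S1) it is a soliton, and its mass is $q$. The mass constraint then forces convergence in $L^2$. The convergence is also uniform, because $u_k-w_k$ is uniformly Lipschitz. Hence $u_k\in\V_\delta$ for large $k$, a contradiction.
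\end{proof}

\subsection{The critical mass}

In the next two lemmas $K=K_*$. Solitons of every width now satisfy the constraint and have bounded energy. A narrow soliton is nevertheless unlikely, because it leaves little mass for the thermal fluctuations. Coordinates near $\M$ were used in \cite{OST} to prove that $Z<\infty$. We need a statement about the Dirichlet form, which we obtain by integration by parts.

\begin{lm}\label{ball}
For every $U\in\M$ we have $\mu(\|u-U\|_\infty\le C/k)\ge e^{-Ck}$.
\end{lm}

\begin{proof}
Let $\mathcal Y=\{\|u\|_\infty\le1/k\}=\{\|\phi\|_\infty\le\lambda^{-1/4}k^{-1/2}\}$. The Brownian small ball estimate gives $\mu_0(\mathcal Y)\ge e^{-Ck}$. Put $u_0=(1-C_1/k)U$. On $u_0+\mathcal Y$ the mass is at most $\|u_0\|_2^2+2\|U\|_1/k+L/k$, which is less than $q$ if $C_1$ is large. Also $E_k\HH(u_0)=O(k)$. Now apply \eqref{CM}.
\end{proof}

\begin{lm}\label{near}
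If $\delta$ is small and $f$ vanishes outside $S_k\cap\V_\delta$, then $\Ent_\mu(f^2)+k\mu(f^2)\le Ck\D_k(f)$.
\end{lm}

\begin{proof}
Put $\|\psi\|_*=\|\psi\|_2+k^{1/4}\|\psi\|_\infty$, and let $\mathsf d(u)$ be the distance from $u$ to $\M$ in this norm. Let $\rho_0=Rk^{-1/2}$, where $R\ge1$ is fixed in Step 2. For each $\rho=2^i\rho_0\le2\delta k^{1/4}$, $i\ge0$, choose a maximal $\rho$-separated set of points $U\in\M$.

On $\M$, the $L^2$ and $L^\infty$ distances are both comparable to the distance between the three parameters, truncated at $1$. So cutoffs in $\mathsf d/\rho$ and $\|u-U\|_*/\rho$ give a partition $\sum\chi_{\rho,U}^2=1$ on $\V_\delta$ with bounded overlap and $\Gamma_k\chi_{\rho,U}\le Ck^{1/2}/(E_k\rho^2)\le Ck^{-1/2}$. On the support of $\chi_{\rho,U}f$, the field $\psi=u-U$ satisfies
\begin{equation}\label{piece}
\|\psi\|_*\le4\rho,\qquad\tn\psi\le C\delta,\qquad\text{and}\quad\mathsf d(u)\ge\rho/2\ \text{ if }\rho>\rho_0 .
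\end{equation}
The errors in \eqref{IMS} total $Ck^{1/2}\mu(f^2)$ and can be absorbed. By (F3), we may therefore assume that \eqref{piece} holds on the support of $f$. Let $\nu=f^2\mu$ be a probability measure, and put $I=\D_k(f)$. Since $k\rho^2\ge1$, it suffices to prove
\begin{equation}\label{two}
\Ent_\mu(f^2)\le C(I+k^2\rho^2),\qquad k\rho^2\le CI .
\end{equation}
We use the fields \eqref{X} with $\zeta=U$.

\emph{Step 1: the entropy.} Let $\Theta=C_2E_k\|\psi\|_2^2$, and let $\tilde\mu=z^{-1}1_{\{\|u\|_\infty<3\}}e^{-\Theta}\mu$ be normalized. For a large fixed $C_2$, (F1) applies to $\tilde\mu$. Lemma \ref{ball} gives $z\ge e^{-Ck}$. Hence
\[
S(\nu|\mu)\le S(\nu|\tilde\mu)-\log z\le C\big(I+\nu(\Gamma_k\Theta)\big)+Ck .
\]
Since $\Gamma_k\Theta\le CE_k\|\psi\|_2^2$, this is the first inequality in \eqref{two}.

\emph{Step 2: the case $\rho>\rho_0$.} The number $a=a(u)$ is within $C\delta$ of the frequency of $U$. By the implicit function theorem there is $\tilde U\in\M$ of frequency $a$ such that $v=u-\tilde U$ is orthogonal to $\tilde U'$ and $i\tilde U$, and $\tn v\le C\delta$. For $j=2,\infty$, these orthogonality conditions imply
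\[
\|v\|_j\le C\|v-(a-\Delta)^{-1}W(\tilde U)v\|_j .
\]
Indeed, suppose that the right side tends to zero along a sequence of unit vectors, with $k\to\infty$. After centring, the functions $(a-\Delta)^{-1}W(\tilde U)v$ are equicontinuous and have uniform exponential decay. So a subsequence converges to a nonzero element of the kernel of the linearized operator on the line. This limit is also orthogonal to the kernel, by (S2), which is impossible.

Now $(1-\Delta)w=(a-\Delta-W(\tilde U))v+O(|v|^2)+O(e^{-ck})$. For small $\delta$ we conclude that $\|v\|_j\le C\|w\|_j+Ce^{-ck}$. Lemma \ref{stein} gives
\[
\rho/2\le\nu(\mathsf d)\le C_3\big(k^{-1/2}+k^{-3/4}\sqrt I\big),
\]
with $C_3\ge1$ independent of $R$. Take $R=2C_3$. Then $I\ge ck^{3/2}\rho^2$, which is more than we need.

\emph{Step 3: the case $\rho=\rho_0$.} Here $\|\psi\|_\infty\le Ck^{-3/4}$, and we must show that $I\ge c$. Let $a$ now be the frequency of $U$, and put $\LL_U=a-\Delta-W(U)$. Since $X_\eta\perp u$,
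\begin{equation}\label{XH}
X_\eta\HH=\ip{\mathcal R}\eta-\frac{\ip u\eta}{\ip uU}\ip{\mathcal R}U,\qquad
\mathcal R=-u''+au-|u|^4u=\LL_U\psi+O(|\psi|^2)+O(e^{-ck}).
\end{equation}

First take $\eta=\partial_aU$. Up to errors $O(e^{-ck})$, we have $\LL_U\eta=-U$ and $\ip U\eta=0$, and the mass constraint gives $-\ip\psi U\ge\frac12\|\psi\|_2^2$. Both $\ip u\eta$ and $\ip{\mathcal R}U$ are $O(k^{-3/4})$. Therefore $X_\eta\HH\ge\frac12\|\psi\|_2^2-Ck^{-3/2}$. Applying \eqref{ibp} to $h=f^2$, we find
\begin{equation}\label{up}
E_k\,\nu(\|\psi\|_2^2)\le C\big(k\sqrt I+\sqrt k\big).
\end{equation}

Next consider the trigonometric polynomials with frequencies in $[-1,1]$ that are orthogonal to $U$. Let $P$ be the projection on this space, and let $\eta_1,\dots,\eta_n$ be an orthonormal basis of it. Then $n\ge ck$ and $X_{\eta_j}\ip\psi{\eta_j}=1$. Apply \eqref{ibp} to $X_{\eta_j}$ and $h=f^2\ip\psi{\eta_j}$, and sum:
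\[
n=\nu\big(E_kX_\eta\HH-\dv X_\eta\big)-2\mu(fX_\eta f),
\]
where $\eta=P\psi$ is substituted after differentiating. Since $\|P\psi\|_{H^2}\le C\|\psi\|_2$ and $P\psi\perp U$, formula \eqref{XH} gives $|X_\eta\HH|\le C\|\psi\|_2^2+Ce^{-ck}$. By the Cauchy--Schwarz inequality,
\[
ck\le CE_k\,\nu(\|\psi\|_2^2)+CI+C .
\]
Together with \eqref{up}, this forces $I\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
The case $p<6$ was settled in Section \ref{s3}. For $p=6$, take a partition $\chi_0^2+\sum_k\chi_k^2=1$ by functions of $\|\phi\|_\infty$, where $k$ runs over the large dyadic numbers. We arrange that $\chi_0$ has bounded support, that $\chi_k$ is supported in $S_k$, and that $\Gamma_k\chi_k\le Ck^{-2}$. Then $\Gamma_m\chi_k\le C$. By \eqref{tr}, $\Ent_\mu(\chi_0^2F^2)\le C(\E_1(F)+\mu(F^2))$.

Let $K<K_*$. For small $\delta$, the set $\V_{2\delta}$ misses the support of $\mu$, so Lemma \ref{far} applies to each $\chi_kF$. Summing with (F3) gives $\Ent_\mu(F^2)\le C(\E_1(F)+\mu(F^2))$. Lemma \ref{tight} proves (i).

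Let $K=K_*$. Combine Lemmas \ref{far} and \ref{near} by a partition subordinate to $\V_\delta$ and the complement of $\V_{\delta/2}$, with $\Gamma_k\chi\le Ck^{-2}$. Using \eqref{comp}, we obtain for $f$ supported in $S_k$
\[
\mu(f^2)\le C\D_k(f),\qquad\Ent_\mu(f^2)\le C\E_1(f)+Ck\D_k(f).
\]
Apply the second inequality to $\chi_kF$ and sum, using \eqref{comp} with $s=\frac12$. This gives $\Ent_\mu(F^2)\le C(\E_{1/2}(F)+\mu(F^2))$. By Lemma \ref{tight}, $\alpha_s>0$ for $s\le\frac12$. The first inequality gives
\[
\sum_{k\ge k_1}\mu(\chi_k^2h^2)\le C\E_1(h)+Ck_1^{-2}\mu(h^2).
\]
Take $k_1$ large and add \eqref{locP}. We get $\gamma_1>0$, and hence $\gamma_s>0$ for all $s\le1$.

Finally, fix $U\in\M$ at scale $k$, and let $F=-\ip u{U''}$. This function is bounded on the support of $\mu$ and has mean zero by phase symmetry. By \eqref{scal}, $\ip{DF}{\sigma^2DF}\le Ck^{-2s}$. It is at least $c$ on the set in Lemma \ref{ball}. Herbst's bound therefore gives
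\[
e^{-Ck}\le\mu(F\ge c)\le e^{-c'\alpha_sk^{2s}}.
\]
Letting $k\to\infty$ shows that $\alpha_s=0$ for $s>\frac12$.
\end{proof}

\end{document}
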